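\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{enumitem}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theoremext}{Theorem}
\renewcommand{\thetheoremext}{\Alph{theoremext}}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\newenvironment{claims}{\begin{enumerate}[topsep=2pt,itemsep=0pt,leftmargin=8mm,label=\textnormal{\textbf{(\alph*)}}]}{\end{enumerate}}
\tikzset{vertex/.style={circle,fill=black!60,minimum size=4pt,inner sep=0pt},
edge/.style={draw=black!30,line width=1.75pt},
lab/.style={font=\scriptsize}}

\newcommand{\df}[1]{{\it #1}}
\newcommand{\END}{\hfill$\vartriangleleft$}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
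\newcommand{\cC}{\mathcal{C}}
\newcommand{\Mon}{\operatorname{Mon}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\begin{center}
{\LARGE Monodromy groups of sets of coverings of the sphere\\[2mm] with prescribed branch points}
\\[5mm]
{\large Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
We consider the connected $d$-sheeted coverings of the Riemann sphere that are simply branched over given points in the plane and have a given ramification profile at infinity. Moving the branch points permutes this finite set, and the problem of determining the resulting monodromy group goes back to Hurwitz. Our main result is that for $d\geq 5$ this group is the alternating or the symmetric group, for every genus and every profile. In the classical case of simple coverings it is always the alternating group. Previously, simple coverings were understood for $d\leq 4$ and, up to index two, when the genus is sufficiently large in terms of~$d$. The proof establishes the irreducibility of a fiber square by induction, and does not use the classification of finite simple groups. As an application, we determine the Galois group of the problem of recovering a polynomial from its critical values.

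\textbf{MSC Class:} 14H30, 14D05, 20F36, 20B15
\end{abstract}

\section{Introduction}
\label{sec:intro}

Pick four distinct complex numbers. Up to substitutions $z\mapsto az+b$, exactly $25$ quintic polynomials have these numbers as their critical values. Each of them is encoded by a tree. Its vertices are the five preimages of a base point, and the edge with label~$i$ joins the two preimages that are exchanged when we walk around the $i$-th critical value. The possible shapes are shown in Figure~\ref{fig:trees}.

\begin{figure}[!ht]
\centering
\setlength{\tabcolsep}{7mm}
\begin{tabular}{ccc}
\begin{tikzpicture}[baseline=0]
\node[vertex] (a) at (0,0) {}; \node[vertex] (b) at (1,0) {};
\node[vertex] (c) at (2,0) {}; \node[vertex] (d) at (3,0) {};
\node[vertex] (e) at (4,0) {};
\draw[edge] (a)--node[lab,above]{$2$}(b) (b)--node[lab,above]{$1$}(c)
(c)--node[lab,above]{$4$}(d) (d)--node[lab,above]{$3$}(e);
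\end{tikzpicture}
&
\begin{tikzpicture}[baseline=0]
\node[vertex] (a) at (0,0.6) {}; \node[vertex] (b) at (0,-0.6) {};
\node[vertex] (c) at (1,0) {}; \node[vertex] (d) at (2,0) {};
\node[vertex] (e) at (3,0) {};
\draw[edge] (a)--node[lab,above]{$1$}(c) (b)--node[lab,below]{$2$}(c)
(c)--node[lab,above]{$4$}(d) (d)--node[lab,above]{$3$}(e);
\end{tikzpicture}
&
\begin{tikzpicture}[baseline=0]
\node[vertex] (a) at (0,0.6) {}; \node[vertex] (b) at (0,-0.6) {};
\node[vertex] (c) at (1,0) {}; \node[vertex] (d) at (2,0.6) {};
\node[vertex] (e) at (2,-0.6) {};
\draw[edge] (a)--node[lab,above]{$1$}(c) (b)--node[lab,below]{$2$}(c)
(c)--node[lab,above]{$3$}(d) (c)--node[lab,below]{$4$}(e);
\end{tikzpicture}
\end{tabular}
\caption{Up to isomorphism, these trees admit $12$, $12$ and $1$ edge labelings.}
\label{fig:trees}
\end{figure}

Now let the first two critical values trade places. If the edges $1$ and $2$ are disjoint, then they exchange their labels. Otherwise, they rotate inside the triangle that they span. This permutes the $25$ polynomials by five $2$-cycles and five $3$-cycles. The permutations that come from all motions of the critical values form the ``monodromy group'', which in this example is the symmetric group~$S_{25}$. Precise definitions follow in \S\ref{sec:main}.

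The same construction applies to rational functions and, more generally, to coverings of the sphere by Riemann surfaces of any genus. The trees are then replaced by connected graphs. A small monodromy group reveals hidden structure among the coverings. For instance, each covering with four sheets has a cubic resolvent, and the monodromy has to preserve the relation of having the same resolvent.

Theorem~\ref{thm:main} states that from five sheets on there is no such structure, provided that all finite branch points are simple: every even permutation of the coverings is realized by a motion of the branch points. If there is no branching at infinity, then by Theorem~\ref{thm:simple} no odd permutation is realized. For example, the $8400$ rational functions of degree five with eight given critical values have monodromy group~$A_{8400}$. Corollary~\ref{cor:main} adds that it suffices to move one branch point, and that coverings of different types are permuted independently.

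The proof compares a graph with the graph obtained by deleting its last edge. In Figure~\ref{fig:trees}, the edge~$4$ ends in a leaf for $16$ of the $25$ trees. Deleting it maps these $16$ trees onto the four trees that encode quartic polynomials. The remaining nine trees fall apart into two smaller trees. In general, we construct motions that permute one part of such a decomposition and leave all other parts fixed. To control these motions we study \emph{pairs} of coverings with the same branch points.

\subsection*{State of the art}

Clebsch \cite{Cl} proved that the monodromy group of simple coverings is transitive, which is the classical route to the irreducibility of the moduli space of curves (see also~\cite{Fu}). The study of the group itself was initiated by Hurwitz \cite{Hu}. For three sheets and genus~$g$, Cohen \cite{Co} identified it as $\mathrm{PSp}(2g+2,\F_3)$. For four sheets it is imprimitive, and was described in terms of symplectic groups by Kluitmann \cite{Kl} and by Eisenbud, Elkies, Harris and Speiser \cite{EEHS}.

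For $d\geq5$ sheets, the strongest earlier result that we know of is due to Roberts and Venkatesh \cite{RV}, and has a precursor in the work of Dunfield and Thurston \cite{DT}. It concerns a much wider class of coverings, and implies that the monodromy group of simple coverings is alternating or symmetric once the genus is sufficiently large in terms of~$d$. This result is asymptotic and relies on the classification of finite simple groups. It requires each ramification profile to occur many times, and so does not cover a single special fiber. Individual cases have been computed by machine; the example of the $25$ quintics appears in \cite{Ro}. We are not aware of an earlier result that covers all genera for some $d\geq 5$, or a fixed genus for infinitely many~$d$.

Our strategy has a parallel in the work of Lubbes, Makhul, Schicho and Warren \cite{LMSW} on realizations of graphs in the plane. They reduce a question about the general fiber of a map to the irreducibility of a fiber square, and prove this irreducibility by deleting a piece of the graph and analyzing the fibers of the resulting comparison map. We use several older ideas. Deducing large monodromy from double transitivity and an element of small support is the method of Harris \cite{Ha}; see \cite{SW} for its use with fiber products. Induction combined with Goursat's lemma is used by Vakil \cite{Va} in Schubert calculus. Deleting the last edge underlies the cut-and-join recursion of Hurwitz \cite{Hu}, and powers of half twists are a standard source of braids that fix a covering (see for example \cite{CW}).

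\subsection*{Overview}

The main results are stated in \S\ref{sec:main}. In \S\ref{sec:pair}, we study pairs of coverings and reduce Theorem~\ref{thm:main} to the existence of a certain subgroup; a lemma on permutation groups is postponed to Appendix~\ref{sec:perm}. In \S\ref{sec:ind}, we construct this subgroup by induction on the number of branch points, and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. In \S\ref{sec:app}, we decide between the alternating and the symmetric group for simple coverings and for polynomials. Finally, \S\ref{sec:more} shows what goes wrong if there is a second special fiber.

\section{Statements of the main results}
\label{sec:main}

\subsection*{Terminology needed for main results}

A \df{tuple} of \df{degree}~$d$ and \df{length}~$r$ is a sequence $x=(x_1,\ldots,x_r)$ of transpositions in the symmetric group~$S_d$. We regard $x$ as a multigraph with vertex set $\{1,\ldots,d\}$ whose $i$-th edge is~$x_i$. This graph is \df{connected} if and only if the entries of $x$ generate~$S_d$. Two transpositions \df{overlap} if they have exactly one point in common. Otherwise they are equal or disjoint, and commute.

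The \df{product} of $x$ is $\pi(x):=x_1\cdots x_r$. The set of connected tuples of length $r$ with product $\rho\in S_d$ is denoted by $T(\rho,r)$. Two tuples are \df{conjugate} if they have the same degree and differ by a relabeling of the vertices. We write $[x]$ for the \df{class} of all tuples conjugate to~$x$. A connected tuple of degree $d\geq3$ has trivial centralizer in~$S_d$.

The \df{braid group} $B_r$ is generated by the mutually conjugate \df{half twists} $\sigma_1,\ldots,\sigma_{r-1}$. It acts on tuples of length $r$ by
\[
\sigma_i\,x:=(x_1,\ldots,x_{i-1},~x_ix_{i+1}x_i,~x_i,~x_{i+2},\ldots,x_r).
\]
This action commutes with conjugation and preserves both the product and the group generated by the entries. By $\Stab(x)\subset B_r$ we mean the stabilizer of the tuple~$x$ itself, rather than of its class. The following theorem is due to Clebsch \cite{Cl} and Hurwitz \cite{Hu} for $\rho=1$; for the general case see Kluitmann \cite{Kl}.

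\begin{theoremext}[Clebsch, Hurwitz, Kluitmann]
\label{thm:trans}
Any two tuples in $T(\rho,r)$ lie in the same $B_r$-orbit.
\end{theoremext}

A \df{type} of degree $d\geq 3$ and length $r$ is a pair $(\mu,r)$, where $\mu$ is a partition of $d$ with $\ell(\mu)$ parts and
\[
r=d+\ell(\mu)-2+2g
\]
for some integer $g\geq 0$, called the \df{genus}. By the Riemann--Hurwitz formula, the cycle type of the product and the length of a connected tuple of degree $d\geq3$ form a type. We set
\[
H(\mu,r):=\{[x] : x \text{ is connected of length $r$ and $\pi(x)$ has cycle type }\mu\}.
\]
The \df{monodromy group} $\Mon(\mu,r)$ is the image of $B_r$ in $\Sym H(\mu,r)$. A permutation group on a set $\Omega$ is \df{full} if it contains the alternating group $\Alt\Omega$.

Let $U_r$ be the space of $r$-element subsets of~$\C$, whose fundamental group is~$B_r$. By Riemann's existence theorem, $H(\mu,r)$ is the set of isomorphism classes of degree $d$ maps $X\to\PP^1$, with $X$ a connected compact Riemann surface of genus~$g$, that have ramification profile $\mu$ over~$\infty$, are simply branched over a given element of~$U_r$, and are unbranched elsewhere. As the branch points vary, these \df{coverings} form the \df{Hurwitz space} $\cH(\mu,r)$. The map $\cH(\mu,r)\to U_r$ is finite and unramified, and its monodromy is the above action of $B_r$ (see \cite{Hu,Fu,RV}). Hence $\Mon(\mu,r)$ is also the Galois group of this map \cite{Ha}. Coverings with $\mu=1^d:=(1,\ldots,1)$ are called \df{simple}.

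Finally, $\delta(\mu,r)$ denotes the number of classes $[x]\in H(\mu,r)$ such that $x_1$ and $x_2$ are disjoint.

\subsection*{Main results and examples}

\begin{theorem}
\label{thm:main}
If $(\mu,r)$ is a type of degree $d\geq5$, then
\[
\Mon(\mu,r)=
\begin{cases}
\Alt H(\mu,r) & \text{if $\delta(\mu,r)$ is divisible by $4$, and}\\
\Sym H(\mu,r) & \text{otherwise.}
\end{cases}
\]
\end{theorem}

In the setting of Clebsch and Hurwitz only the first case occurs.

\begin{theorem}
\label{thm:simple}
For all $d\geq5$ and $g\geq0$, the monodromy group of the simple coverings of degree $d$ and genus $g$ is the alternating group.
\end{theorem}

Let $F_i\subset B_r$ be the group of pure braids that become trivial when the $i$-th strand is deleted. These are the motions in which only the $i$-th branch point moves.

\begin{corollary}
\label{cor:main}
Let $r\geq4$, and let $\mu$ range over all partitions such that $(\mu,r)$ is a type of degree at least five. Then $F_1$ induces on the disjoint union of the sets $H(\mu,r)$ the group
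\[
\prod_\mu \Alt H(\mu,r).
\]
In particular, if $0\leq m_\mu\leq|H(\mu,r)|-2$ for all~$\mu$, then the space of sequences of pairwise non-isomorphic coverings with the same finite branch points, consisting of $m_\mu$ coverings of type $(\mu,r)$ for each~$\mu$ in a fixed order, is irreducible.
\end{corollary}

\begin{example}
\label{exm:quintic}
The set $H((5),4)$ consists of the $25$ trees of Figure~\ref{fig:trees}. The edges $1$ and $2$ are disjoint in six of the paths and in four of the trees of the second shape. Thus $\delta((5),4)=10$ and $\Mon((5),4)\cong S_{25}$.
\END
\end{example}

\begin{example}
\label{exm:quartic}
The assumption $d\geq5$ cannot be dropped. The surjection $S_4\to S_3$ sends transpositions to transpositions and induces a $B_6$-equivariant map from the $120$ classes in $H(1^4,6)$ onto the $40$ classes in $H(1^3,6)$. Its fibers are blocks of size three for $\Mon(1^4,6)$.
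\END
\end{example}

\section{Pairs of coverings as a fiber product}
\label{sec:pair}

The \df{fiber square} of a type is the space of pairs of different coverings with the same branch points:
\[
P(\mu,r):=\bigl(\cH(\mu,r)\times_{U_r}\cH(\mu,r)\bigr)\setminus\text{diagonal}.
\]
Its irreducible components correspond to the $B_r$-orbits of ordered pairs of different classes. So $P(\mu,r)$ is irreducible if and only if $\Mon(\mu,r)$ is $2$-transitive.

In this section, we show that each component of $P(\mu,r)$ contains a pair $([x],[y])$ such that the first two entries overlap in one tuple and commute in the other. One tuple is then fixed by $\sigma_1^3$ and the other by~$\sigma_1^2$. From this we deduce that the two stabilizers generate the braid group. We end the section with a criterion for the irreducibility of the fiber square that also implies that the monodromy group is full.

We use two standard facts. Multiplying a permutation by a transposition cuts a cycle in two if both points of the transposition lie in this cycle, and otherwise joins two cycles. Secondly, the product of a tree of degree $d$ is a $d$-cycle, and each $d$-cycle is the product of exactly $d^{d-2}$ trees \cite{De}.

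\begin{lemma}[moves]
\label{lem:moves}
Suppose that $x$ is a tuple of degree $d$ and length~$r$.
\begin{claims}
\item If $x_i$ and $x_{i+1}$ are equal, are disjoint, or overlap, then $\Stab(x)$ contains $\sigma_i$, $\sigma_i^2$, or $\sigma_i^3$, respectively.
\item For $i_1<\cdots<i_k$, there is a braid $\beta$, depending only on these indices, such that $\beta x$ starts with $x_{i_1},\ldots,x_{i_k}$.
\item If $x$ is connected and $u$ is a vertex, then for some braid~$\beta$ the first $d-1$ entries of $\beta x$ are the transpositions that contain~$u$.
\item If $x$ is connected and $t\in S_d$ is a transposition, then for some braid $\beta$ the last entry of $\beta x$ is~$t$.
\end{claims}
\end{lemma}

\begin{proof}
(a) This is a direct computation.

(b) The braid $\sigma_i^{-1}$ moves the entry $x_{i+1}$ one step to the left without changing it. We move $x_{i_1},\ldots,x_{i_k}$ to the front in this way, one after the other.

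(c) By (b), we may assume that the first $d-1$ entries form a tree. Its product is a $d$-cycle, which is also the product of the transpositions containing~$u$ in a suitable order. Now apply Theorem~\ref{thm:trans} to the first $d-1$ entries.

(d) By (c), we may assume that $t$ is an entry. The braid $\sigma_i$ moves the $i$-th entry one step to the right without changing it.
\end{proof}

\begin{lemma}
\label{lem:spread}
If $x$ is a connected tuple of length $r$ such that $x_1$ and $x_2$ overlap, then $\sigma_1$ and $\Stab(x)$ generate~$B_r$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the group that they generate. We are free to replace $(x,\Gamma)$ by $(\beta x,\beta\Gamma\beta^{-1})$ for a braid~$\beta$, since this preserves the inclusion $\Stab(x)\subset\Gamma$. We show by induction on $2\leq j\leq r$ that after such a replacement
\begin{itemize}[topsep=2pt,itemsep=0pt]
\item $\Gamma$ contains $B_j=\langle\sigma_1,\ldots,\sigma_{j-1}\rangle$, and
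\item the edges $x_1,\ldots,x_j$ form a connected graph on a set $W$ of at least three vertices.
\end{itemize}
For $j=2$ this is the hypothesis. Suppose that it holds for some $j<r$. As $x$ is connected, some entry $x_l$ with $l>j$ meets~$W$. We move it to position $j+1$ by a braid in $\sigma_{j+1},\ldots,\sigma_{r-1}$. This braid commutes with $B_j$ and does not change $x_1,\ldots,x_j$. It remains to show that $\sigma_j\in\Gamma$.

For all $\gamma\in B_j$, the group $\Gamma$ contains $\gamma\Stab(x)\gamma^{-1}=\Stab(\gamma x)$. By Lemma~\ref{lem:moves}(d), we can choose $\gamma$ such that the $j$-th entry of $\gamma x$ is any given transposition of~$W$. If both points of $x_{j+1}$ lie in~$W$, then we choose $x_{j+1}$ itself and obtain $\sigma_j\in\Gamma$. Otherwise, since $|W|\geq3$, one transposition of $W$ overlaps $x_{j+1}$ and another one is disjoint from it. By Lemma~\ref{lem:moves}(a), both $\sigma_j^3$ and $\sigma_j^2$ lie in~$\Gamma$, and hence so does~$\sigma_j$.
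\end{proof}

\begin{lemma}
\label{lem:pattern}
Let $x$ and $y$ be connected tuples of length $r$ such that $x$ has degree $d\geq5$. Suppose that, for all $\beta\in B_r$, the first two entries of $\beta x$ overlap if and only if the first two entries of $\beta y$ overlap. Then $x$ and $y$ are conjugate.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:moves}(b), the hypothesis holds for any two positions instead of the first two. We may apply a braid to both tuples, and we may conjugate each of them. By Lemma~\ref{lem:moves}(c), we can therefore assume that $x_i=(i~d)$ for $1\leq i\leq d-1$. Then $y_1,\ldots,y_{d-1}$ overlap pairwise. Four or more pairwise overlapping transpositions form a star. Hence $y$ has degree at least~$d$, and we can assume that $y_i=x_i$ for $1\leq i\leq d-1$.

Let $d\leq l\leq r$. For each transposition $t\in S_d$, Lemma~\ref{lem:moves}(d) gives a braid on the first $d-1$ strands that turns the $(d-1)$-th entry of both tuples into~$t$. It does not change $x_l$ or~$y_l$. Thus $x_l$ and $y_l$ overlap the same transpositions of~$S_d$.

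A transposition with zero, one or two points in $\{1,\ldots,d\}$ overlaps $0$, $d-1$ or $2(d-2)$ transpositions of~$S_d$, respectively. These numbers are different, so $y_l\in S_d$. The transpositions that overlap $(p~q)\in S_d$ form a complete bipartite graph with parts of sizes $2$ and $d-2>2$, and this graph determines $\{p,q\}$. Hence $y_l=x_l$. So $x$ and $y$ have the same entries, and as $y$ is connected, they also have the same degree.
\end{proof}

\begin{proposition}[pairs]
\label{prp:pair}
Let $x$ and $y$ be connected tuples of length $r$ such that $x$ has degree at least five. If $x$ and $y$ are not conjugate, then $\Stab(x)$ and $\Stab(y)$ generate~$B_r$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:pattern}, after applying a braid to both tuples, the first two entries overlap in one of them and commute in the other. By Lemma~\ref{lem:moves}(a), the group generated by the stabilizers contains $\sigma_1^3$ and $\sigma_1^2$, and thus~$\sigma_1$. Now apply Lemma~\ref{lem:spread} to the tuple whose first two entries overlap.
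\end{proof}

\begin{lemma}
\label{lem:prim}
Suppose that $(\mu,r)$ is a type of degree at least five.
\begin{claims}
\item The group $\Mon(\mu,r)$ is primitive.
\item If a normal subgroup $K\subset B_r$ acts nontrivially on $H(\mu,r)$, then $K$ is transitive on $T(\rho,r)$ for every $\rho$ of cycle type~$\mu$.
\end{claims}
\end{lemma}

\begin{proof}
(a) The group is transitive by Theorem~\ref{thm:trans}. If a block contains two different classes $[x]$ and~$[y]$, then it is preserved by $\Stab(x)$ and $\Stab(y)$. By Proposition~\ref{prp:pair} it is preserved by~$B_r$, and so it is all of $H(\mu,r)$.

(b) Choose $x\in T(\rho,r)$ and $\kappa\in K$ such that $[\kappa x]\neq[x]$. The group $K\cdot\Stab(x)$ contains $\Stab(x)$ and $\Stab(\kappa x)=\kappa\Stab(x)\kappa^{-1}$. By Proposition~\ref{prp:pair} it equals~$B_r$. Thus $Kx=B_rx=T(\rho,r)$ by Theorem~\ref{thm:trans}.
\end{proof}

The \df{support} of a permutation, or of a group of permutations, is the set of points that it moves. A subgroup $K$ of a permutation group is an \df{$(n,k)$-subgroup} if
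\begin{itemize}[topsep=2pt,itemsep=0pt]
\item $K$ is transitive on its support, and
\item this support has a $K$-invariant partition into $n$ sets of size~$k$, on which $K$ induces a full group.
\end{itemize}

\begin{lemma}[permutation groups]
\label{lem:perm}
Let $G$ be a primitive group on a finite set~$\Omega$ with an $(n,k)$-subgroup $K$ such that $n\geq4k+1$.
\begin{claims}
\item If $k=1$ or $\supp K\neq\Omega$, then $G$ is $2$-transitive.
\item If $G$ is $2$-transitive, then $G$ is full.
\end{claims}
\end{lemma}

\begin{proof}
See Appendix~\ref{sec:perm}.
\end{proof}

\begin{proposition}
\label{prp:crit}
Let $(\mu,r)$ be a type of degree at least five. Suppose that $\Mon(\mu,r)$ has an $(n,k)$-subgroup $K$ with $n\geq4k+1$, and that $k=1$ or $\supp K\neq H(\mu,r)$. Then $P(\mu,r)$ is irreducible and $\Mon(\mu,r)$ is full.
\end{proposition}

\begin{proof}
Combine Lemma~\ref{lem:prim}(a) with Lemma~\ref{lem:perm}.
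\end{proof}

\section{Fiber squares are irreducible}
\label{sec:ind}

We now construct the subgroup required by Proposition~\ref{prp:crit}, using induction on the length. Deleting the last edge decomposes $H(\mu,r)$ into parts. All but one of these parts admit a ``comparison map'' to the set of classes of a shorter type. We single out one part and show that, for each other part, there are many braids that act trivially on it. Commutators of such braids act trivially on all other parts at once, and they will form our subgroup.

Let $(\mu,r)$ be a type of degree $d\geq5$, and put $\Omega:=H(\mu,r)$. For $[x]\in\Omega$, the graph $x':=(x_1,\ldots,x_{r-1})$ has at most two components. We call $[x]$ \df{split} if $x'$ has two components that each contain an edge. Otherwise, we remove the isolated vertex of~$x'$, if there is one. This gives a connected tuple $x^-$ of degree $d$ or $d-1$, which is defined up to conjugation.

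For a partition $\lambda$ of $d$ or $d-1$, let $\Omega_\lambda$ be the set of classes $[x]\in\Omega$ that are not split and for which $\pi(x^-)$ has cycle type~$\lambda$. The set of split classes and the sets $\Omega_\lambda$ partition~$\Omega$. They are invariant under $B_{r-1}=\langle\sigma_1,\ldots,\sigma_{r-2}\rangle$, and the \df{comparison maps}
\[
\cC_\lambda\colon\Omega_\lambda\to H(\lambda,r-1),\quad [x]\mapsto[x^-]
\]
are $B_{r-1}$-equivariant.

If $(\mu,r)\neq((5),4)$, then we define a \df{reduced type} $(\nu,r-1)$ as follows, where $g$ is the genus of $(\mu,r)$.
\begin{enumerate}[topsep=2pt,itemsep=0pt,leftmargin=20mm,label=\textbf{Case~\arabic*.}]
\item If $\ell(\mu)\geq2$, then we choose two parts $a,b$ of $\mu$ and replace them by $a+b$.
\item If $\mu=(d)$ and $g\geq1$, then $\nu:=(d-1,1)$.
\item If $\mu=(d)$ and $g=0$, then $d\geq6$ and $\nu:=(d-1)$.
\end{enumerate}
The reduced type has genus $g$, $g-1$ and~$0$, respectively. Its degree~$e$ is $d$ in Cases 1 and~2, and $d-1$ in Case~3. In particular $e\geq5$.

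\begin{lemma}[comparison maps]
\label{lem:comp}
With the above notation, the following hold.
\begin{claims}
\item Each fiber of each comparison map has at most $\binom d2$ elements.
\item All fibers of $\cC_\nu$ have the same size $k$, and $1\leq k\leq e$.
\item If $\rho\in S_e$ has cycle type~$\nu$, then there is a $B_{r-1}$-equivariant surjection $T(\rho,r-1)\to\Omega_\nu$.
\item We have $k=1$ or $\Omega_\nu\neq\Omega$.
\end{claims}
\end{lemma}

\begin{proof}
Let $y$ be a connected tuple of length $r-1$ and degree $d$ or $d-1$, whose product $\rho$ has cycle type~$\lambda$. We view its entries in~$S_d$, where its centralizer is trivial. Call a transposition $t\in S_d$ admissible if $(y,t)$ is connected and $\rho t$ has cycle type~$\mu$. This depends only on $\rho$ and the degree of~$y$. The map $t\mapsto[(y,t)]$ is a bijection from the admissible transpositions to the fiber $\cC_\lambda^{-1}([y])$. This proves~(a).

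Now let $\lambda=\nu$. In Case~1, the admissible transpositions are those that cut a cycle of $\rho$ of length $a+b$ into cycles of lengths $a$ and~$b$. Each cycle of length $a+b$ has at least one and at most $a+b$ such cuts. In Cases 2 and~3, the admissible transpositions are the $d-1$ transpositions that join the $(d-1)$-cycle of $\rho$ to the remaining point. This proves~(b).

In all cases, the centralizer of $\rho$ in $S_e$ acts transitively on the admissible transpositions. So for any fixed admissible~$t$, the map $y\mapsto[(y,t)]$ is a surjection as in~(c).

It remains to prove (d). If $\mu=1^d$, then $t=\rho$ is the only admissible transposition and $k=1$. Otherwise, we may assume that $\Omega\neq\varnothing$, and by Lemma~\ref{lem:moves}(d) we can prescribe the last entry of a tuple $x$ with given product. In Case~1, we let $x_r$ cut a cycle of~$\pi(x)$. Then $\pi(x')$ has more cycles than $\pi(x)$, so $[x]\notin\Omega_\nu$. In Cases 2 and~3, we let $x_r$ cut $\pi(x)$ into cycles of lengths $d-2$ and~$2$. Then $\pi(x')$ has no fixed point, and again $[x]\notin\Omega_\nu$. The assumption $\Omega\neq\varnothing$ is justified by the next lemma, whose proof uses only~(b).
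\end{proof}

\begin{lemma}
\label{lem:size}
If $(\mu,r)$ is a type of degree $d\geq5$, then $|H(\mu,r)|\geq d^{d-3}\geq d^2$.
\end{lemma}

\begin{proof}
If $\mu=(d)$ and the genus is zero, then the first inequality is an equality. Indeed, a $d$-cycle is the product of $d^{d-2}$ trees, and its centralizer has order $d$ and permutes them freely. Otherwise, the reduced type has the same degree and $\cC_\nu$ is surjective by Lemma~\ref{lem:comp}(b). The assertion follows by induction on~$r$.
\end{proof}

For the next two lemmas, fix a type $(\nu,s)$ of degree at least five whose monodromy group is full. Put $n:=|H(\nu,s)|$, so that $n\geq25$. We call a subgroup of $B_s$ \df{large} if it induces a full group on $H(\nu,s)$. The \df{kernel} of a $B_s$-set is the normal subgroup of braids that act trivially on it.

\begin{lemma}[large subgroups]
\label{lem:large}
\leavevmode
\begin{claims}
\item A subgroup that acts nontrivially on $H(\nu,s)$ and is normalized by a large subgroup is large.
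\item If two large subgroups normalize each other, then their intersection is large.
\item The group of pure braids, the groups $F_1,\ldots,F_s$, and $F_1\cap\cdots\cap F_s$ are large.
\item Let $X\to Y$ be an equivariant map of finite $B_s$-sets whose fibers have fewer than $n$ elements. If the kernel of $Y$ is large, then so is the kernel of~$X$.
\end{claims}
\end{lemma}

\begin{proof}
(a) The group $A_n$ is simple and has trivial centralizer in~$S_n$. Therefore a nontrivial subgroup of $S_n$ that is normalized by $A_n$ contains~$A_n$.

(b) The intersection contains the commutators of elements of the two subgroups, and $[A_n,A_n]=A_n$.

(c) By Lemma~\ref{lem:moves}(c), there is a class $[y]\in H(\nu,s)$ such that $y_1$ and $y_2$ overlap. It is fixed by~$\sigma_1^3$. If it were fixed by~$\sigma_1^2$, then it would be fixed by~$\sigma_1$, and by all of $B_s$ according to Lemma~\ref{lem:spread}. This is impossible, so $\sigma_1^2\in F_1$ acts nontrivially. The group of pure braids is normal in~$B_s$, and hence large by~(a). The groups $F_i$ are conjugate in~$B_s$ and normal in the group of pure braids, so they are large by~(a). Their intersection is large by repeated use of~(b).

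(d) Let $L$ be the kernel of $Y$, and let $L_0$ be its intersection with the kernel of~$X$. Then $L/L_0$ embeds in a product of symmetric groups of degree less than~$n$. Its composition factors thus have order at most $(n-1)!<|A_n|$. If $L_0$ acted trivially on $H(\nu,s)$, then $A_n$ would be one of these factors. So $L_0$ acts nontrivially, and it is large by~(a).
\end{proof}

\begin{lemma}[kernels]
\label{lem:ker}
\leavevmode
\begin{claims}
\item If $(\lambda,s)\neq(\nu,s)$ is a type of degree at least five whose monodromy group is full, then the kernel of $H(\lambda,s)$ is large.
\item If $(\nu,s)$ has degree five, then the set of all classes of tuples of degree four and length~$s$ has a large kernel.
\item The group $F_1\cap\cdots\cap F_s$ fixes every tuple of length $s$ with two components that each contain an edge.
\end{claims}
\end{lemma}

\begin{proof}
(a) Suppose not. By Lemma~\ref{lem:large}(a), this kernel acts trivially on $H(\nu,s)$, so that $\Mon(\nu,s)$ is a quotient of $\Mon(\lambda,s)$. Both are alternating or symmetric groups of degree at least~$25$. Hence the quotient map is an isomorphism and the degrees agree. In degree greater than six, such an isomorphism is induced by a bijection of the underlying sets. We obtain an equivariant bijection $H(\nu,s)\to H(\lambda,s)$, say with $[x]\mapsto[y]$. Then $[x]$ is fixed by $\Stab(x)$ and $\Stab(y)$. The tuples $x$ and $y$ have different types and so are not conjugate. By Proposition~\ref{prp:pair}, the class $[x]$ is fixed by~$B_s$, a contradiction.

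(b) Notice that $s\geq4$. First suppose that $s\geq5$. The full twist $z:=(\sigma_1\sigma_2\sigma_3)^4$ conjugates the first four entries of a tuple by their product and fixes the other entries. As $S_4$ has exponent~$12$, the braid $z^{12}$ fixes all tuples of degree four. By Lemma~\ref{lem:moves}(c), there is $[y]\in H(\nu,s)$ whose first four entries form a tree. Their product is a $5$-cycle~$c$. If $z^{12}y$ were conjugate to~$y$, then the conjugating element would be~$c^{12}$, because these four entries have trivial centralizer. But the $5$-cycle $c^{12}$ does not commute with~$y_5$. Hence $z^{12}$ moves~$[y]$, and Lemma~\ref{lem:large}(a) applies.

Now suppose that $s=4$. The surjection $S_4\to S_3$ induces an equivariant map from the classes of tuples of degree four to the classes of tuples of degree three. Its fibers have at most $2^4=16$ elements, since each transposition of $S_3$ lifts to two transpositions of~$S_4$. Its target has $1+(3^4-3)/6=14$ elements. As $n\geq25$, we can apply Lemma~\ref{lem:large}(d) first to the map from the target to a point, and then to the map itself.

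(c) If two adjacent entries lie in different components, then the corresponding half twist and its inverse merely interchange them. Therefore a pure braid acts on the entries in one component through the braid that is obtained by deleting the strands of the other component. At least one strand is deleted, so for an element of $F_1\cap\cdots\cap F_s$ the resulting braid is trivial.
\end{proof}

\begin{lemma}[induction step]
\label{lem:step}
Let $(\mu,r)\neq((5),4)$ be a type of degree $d\geq5$. Suppose that all types of length $r-1$ and degree at least five have a full monodromy group. Then $P(\mu,r)$ is irreducible and $\Mon(\mu,r)$ is full.
\end{lemma}

\begin{proof}
We use the notion of large subgroups of $B_{r-1}$ with respect to the reduced type $(\nu,r-1)$. Let $e$ be its degree, let $n:=|H(\nu,r-1)|$, and let $k$ be the size of the fibers of~$\cC_\nu$. By Lemmas~\ref{lem:comp}(b) and~\ref{lem:size},
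\[
n\geq e^2\geq4e+1\geq4k+1
\qquad\text{and}\qquad
n\geq(d-1)^2>\tbinom d2.
\]

We claim that each part of $\Omega=H(\mu,r)$ other than $\Omega_\nu$ has a large kernel. For the set of split classes, this follows from Lemmas~\ref{lem:ker}(c) and~\ref{lem:large}(c). Now let $\lambda\neq\nu$ be such that $\Omega_\lambda\neq\varnothing$. If $(\lambda,r-1)$ has degree at least five, then the kernel of $H(\lambda,r-1)$ is large by Lemma~\ref{lem:ker}(a). Otherwise its degree is four and $d=e=5$, so that this kernel is large by Lemma~\ref{lem:ker}(b). The fibers of $\cC_\lambda$ have fewer than $n$ elements by Lemma~\ref{lem:comp}(a). Thus the kernel of $\Omega_\lambda$ is large by Lemma~\ref{lem:large}(d), and the claim holds.

Let $K\subset B_{r-1}$ be the kernel of $\Omega\setminus\Omega_\nu$. It is an intersection of finitely many large normal subgroups, and hence large by Lemma~\ref{lem:large}(b). By Lemma~\ref{lem:prim}(b), it is transitive on $T(\rho,r-1)$ for $\rho$ of cycle type~$\nu$. So it is transitive on $\Omega_\nu$ by Lemma~\ref{lem:comp}(c). It permutes the $n$ fibers of~$\cC_\nu$ and induces a full group on them. The image of $K$ in $\Mon(\mu,r)$ is therefore an $(n,k)$-subgroup with support~$\Omega_\nu$. By Lemma~\ref{lem:comp}(d), all hypotheses of Proposition~\ref{prp:crit} are satisfied.
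\end{proof}

For the induction basis we recall a standard fact about permutations $f$ and $h$ (see \cite[\S1.6]{DM}). If $S:=\supp f\cap\supp h$, then
\begin{equation}
\label{eqn:comm}
\supp(fhf^{-1}h^{-1})\subset S\cup f(S)\cup h(S),
\text{ and $fhf^{-1}h^{-1}$ is a $3$-cycle if $|S|=1$.}
\end{equation}

\begin{lemma}[induction basis]
\label{lem:basis}
The group $\Mon((5),4)$ is full.
\end{lemma}

\begin{proof}
The set $H((5),4)$ consists of the edge-labeled trees of Figure~\ref{fig:trees}. We determine the support of $f:=w^8$, where $w:=\sigma_1^2\sigma_2^{-2}$.

First suppose that the edge $x_4$ ends in a leaf, so that $(x_1,x_2,x_3)$ is a tree on four vertices. There are four classes of such trees. The braid $\sigma_1^3$ fixes each of them. Indeed, if the edges $1$ and $2$ are disjoint, then they are the outer edges of a path, and interchanging them does not change the class. Thus $B_3$ acts on the four classes through~$A_4$. Since $\sigma_1$ and $\sigma_2$ are conjugate, $w$ lies in the commutator subgroup of~$B_3$, and so $w^2$ fixes all four classes. This means that $w^2$ conjugates $(x_1,x_2,x_3)$ by an element of $S_4$ that commutes with the $4$-cycle $x_1x_2x_3$. The order of this element divides four, and hence $fx=x$.

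Otherwise, deleting $x_4$ leaves a single edge and a path with two edges. Let $I\subset\{1,2,3\}$ be the set of labels on this path; it is preserved by $\sigma_1^2$ and~$\sigma_2^2$. If $I=\{1,3\}$, then both these braids fix~$x$. If $I=\{1,2\}$, then $\sigma_2^2$ acts trivially and $fx=\sigma_1^{16}x=\sigma_1x$. The half twist $\sigma_1$ cyclically permutes the three classes in which the edge~$4$ meets both edges of the path, only the first, or only the second. So $f$ moves~$[x]$. In the same way, $f$ moves $[x]$ if $I=\{2,3\}$.

We have shown that $f$ moves a tree if and only if deleting the edge~$4$ leaves the edge $1$ or the edge $3$ as a component. By the same argument, $h:=(\sigma_3^2\sigma_2^{-2})^8$ moves a tree if and only if deleting the edge~$1$ leaves the edge $4$ or the edge $2$ as a component. A tree in both supports is a path whose inner edges are $1$ and~$4$. Of the two such paths, with consecutive labels $2,1,4,3$ and $3,1,4,2$, exactly the first one lies in both supports. By \eqref{eqn:comm}, the group $\Mon((5),4)$ contains a $3$-cycle. It is primitive by Lemma~\ref{lem:prim}(a), and hence full by Jordan's Theorem~\ref{thm:jordan}(b) in Appendix~\ref{sec:perm}.
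\end{proof}

\begin{lemma}
\label{lem:sign}
If $(\mu,r)$ is a type of degree at least five, then $\sigma_1$ has no fixed point among the classes $[x]\in H(\mu,r)$ such that $x_1$ and $x_2$ are disjoint. Its sign on $H(\mu,r)$ is $(-1)^{\delta(\mu,r)/2}$.
\end{lemma}

\begin{proof}
Suppose that $x_1$ and $x_2$ are disjoint and that $\gamma\in S_d$ conjugates $x$ to $\sigma_1x=(x_2,x_1,x_3,\ldots,x_r)$. Let $W$ be the set of the four points of $x_1$ and~$x_2$. Then $\gamma$ preserves $W$ and moves each of its points. If $i\geq3$ and $x_i$ contains $u\in W$, then $x_i=(u~\gamma(u))$, because $\gamma$ commutes with~$x_i$. So no edge leaves~$W$, which is impossible in a connected graph with at least five vertices.

By Lemma~\ref{lem:moves}(a), it follows that these classes form $\delta(\mu,r)/2$ cycles of length two, and that all other cycles of $\sigma_1$ have length one or three.
\end{proof}

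\begin{proof}[Proof of Theorem~\ref{thm:main}]
A type of degree at least five has length at least four, and $((5),4)$ is the only one of length four. By Lemmas~\ref{lem:basis} and~\ref{lem:step} and induction on~$r$, the group $\Mon(\mu,r)$ is full. It is generated by conjugates of~$\sigma_1$, and so it is alternating if and only if $\sigma_1$ is an even permutation. Now apply Lemma~\ref{lem:sign}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
There are finitely many types of length~$r$. The group $F_1$ is generated by braids that are conjugate to $\sigma_1^2$ in~$B_r$, and so it acts by even permutations on each $H(\mu,r)$. Fix one of the types and consider large subgroups with respect to it. By Theorem~\ref{thm:main} and Lemma~\ref{lem:ker}(a), the kernels of the other sets $H(\lambda,r)$ are large. By Lemma~\ref{lem:large}(b) and~(c), so are their intersections with the group of pure braids, and so is the common intersection of these groups with~$F_1$. Thus $F_1$ induces each factor of the product separately, which proves the first assertion.

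The space in the second assertion is a finite unramified covering of~$U_r$. Its monodromy is transitive, because $A_N$ is $(N-2)$-transitive. Hence it is smooth and connected.
\end{proof}

\section{Application to simple coverings and polynomials}
\label{sec:app}

In this section, we evaluate the criterion of Theorem~\ref{thm:main} in the two extreme cases $\mu=1^d$ and $\mu=(d)$, the latter in genus zero. The first case rests on a parity statement, which we obtain by rotating the branch points by a quarter turn.

\begin{lemma}
\label{lem:even}
Let $\kappa:=(2,2,1^{d-4})$ with $d\geq5$. If $(\kappa,m)$ is a type, then $|H(\kappa,m)|$ is even.
\end{lemma}

\begin{proof}
The length $m=2d-4+2g$ is even and at least six. We write $m=j+4q$ with $j\in\{0,2\}$ and $q\geq1$, and we denote a connected tuple whose product has cycle type $\kappa$ by
\[
y=(u_1,\ldots,u_j;\,t_1,\ldots,t_{4q}).
\]
Put $\rho:=\pi(y)$ and $u:=u_1\cdots u_j$, so that $\rho^2=1$. Let $Y$ be the set of those tuples $y$ for which $u^3=1$. For $j=0$ this is no restriction. For $j=2$ it excludes exactly the tuples in which $u_1$ and $u_2$ are disjoint, and by Lemma~\ref{lem:sign} these form an even number of classes. It therefore suffices to show that $Y$ consists of an even number of classes.

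We define
\[
\alpha(y):=(t_1u_1t_1,\ldots,t_1u_jt_1;~t_2,\ldots,t_{4q},\rho t_1\rho).
\]
The product of $\alpha(y)$ is $t_1\rho\cdot\rho t_1\rho=\rho$. Hence the group generated by the entries of $\alpha(y)$ contains $\rho$ and~$t_1$, and so $\alpha(y)$ is connected. Thus $\alpha$ maps $Y$ to itself, and it commutes with conjugation. Since $t_1\cdots t_{4q}=u^{-1}\rho$, the map $\alpha^{4q}$ acts on the entries by
\[
u_i\mapsto\rho\,(u\,u_i\,u^{-1})\,\rho
\qquad\text{and}\qquad
t_i\mapsto\rho\,t_i\,\rho.
\]
As $u^3=1$ and $\rho^3=\rho$, the map $\beta:=\alpha^{3q}$ satisfies $\beta^4(y)=\rho y\rho$. So $\beta$ permutes the classes in~$Y$, and its order on them divides four.

Suppose that $\beta(y)=\gamma y\gamma^{-1}$ for some $\gamma\in S_d$. Then $\gamma^4y\gamma^{-4}=\rho y\rho$, and hence $\gamma^4=\rho$. But the $2$-cycles of $\gamma^4$ come from the $8$-cycles of~$\gamma$, in groups of four, whereas $\rho$ has exactly two $2$-cycles. So $\beta$ fixes no class, and all its orbits have size two or four.
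\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Let $[x]\in H(1^d,r)$ be such that $x_1$ and $x_2$ are disjoint. The tuple $y:=(x_3,\ldots,x_r)$ has product $x_2x_1$, of cycle type $\kappa=(2,2,1^{d-4})$. The two points of $x_1$ lie in one cycle of this product, and thus in one component of~$y$. The same holds for~$x_2$, and so $y$ is connected. Conversely, each connected tuple $y$ of length $r-2$ whose product has cycle type~$\kappa$ arises from exactly two such tuples~$x$. These are not conjugate, as $y$ has trivial centralizer. Hence
\[
\delta(1^d,r)=2\,|H(\kappa,r-2)|.
\]
This number is divisible by four by Lemma~\ref{lem:even}, and Theorem~\ref{thm:main} applies.
\end{proof}

The coverings of type $((d),d-1)$ are the polynomials of degree $d$ with $d-1$ distinct critical values, up to substitutions $z\mapsto az+b$.

\begin{corollary}
\label{cor:poly}
Let $d\geq5$ and $N:=d^{d-3}$. The monodromy group of the $N$ polynomials of degree $d$ with a given set of $d-1$ critical values is $S_N$ if $d\equiv1\pmod 4$, and $A_N$ otherwise.
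\end{corollary}

\begin{proof}
By Cayley's formula for forests \cite{Mo}, a given path with two edges lies in $3d^{d-4}$ trees with vertex set $\{1,\ldots,d\}$. There are $d(d-1)(d-2)$ ordered pairs of overlapping transpositions, and $(d-3)!$ ways to label the other edges of such a tree. Dividing by $d!$, we find $3d^{d-4}$ classes in which the first two entries overlap. A tree has no repeated edges, and so
\[
\delta((d),d-1)=d^{d-3}-3d^{d-4}=(d-3)\,d^{d-4}.
\]
For $d\geq5$, this number fails to be divisible by four if and only if $d\equiv1\pmod4$.
\end{proof}

In particular, for $d\geq 5$ a general polynomial of degree $d$ cannot be recovered from its critical values by radicals.

\section{On coverings with several special fibers}
\label{sec:more}

Theorem~\ref{thm:main} allows arbitrary ramification over one point. The following example shows that its naive extension to two such points is false.

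Consider the rational functions $f$ of degree six that have profile $(2,2,2)$ over both $0$ and~$\infty$, and are simply branched over four further points $b_1,\ldots,b_4$. All zeros and poles of $f$ are double, so $f=h^2$ for a rational function $h$ of degree three, which is unique up to sign. The critical values of $h$ are square roots of $b_1,\ldots,b_4$. Up to a common sign there are eight choices for these roots, and each choice is realized by $|H(1^3,4)|=4$ coverings~$h$. Thus the $32$ coverings $f$ fall into eight blocks of size four. Every motion of the points $b_i$ in $\C\setminus\{0\}$ preserves this partition, and so the monodromy group is not full.

In this example, the local monodromies of $f$ generate a proper subgroup of~$S_6$. With only one special fiber this cannot happen, since then the transpositions alone generate a transitive group. It is natural to ask for which ramification profiles the monodromy group remains full if we keep only the coverings whose local monodromies generate~$S_d$. The same question can be asked for coverings of a curve of positive genus. We leave both questions open.

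\appendix

\section{The permutation group lemma}
\label{sec:perm}

This appendix contains the proof of Lemma~\ref{lem:perm}. It relies on two classical results of Jordan, for which we refer to \cite[Theorems~13.1 and~13.3]{Wi}. The averaging in its last step is in the spirit of Bochert's bounds for $2$-transitive groups (see \cite[\S5.4]{DM}).

\begin{theoremext}[Jordan]
\label{thm:jordan}
Let $G$ be a primitive group on a finite set~$\Omega$.
\begin{claims}
\item If a nontrivial subgroup of $G$ is transitive on its support, and this support is a proper subset of~$\Omega$, then $G$ is $2$-transitive.
\item If $G$ contains a $3$-cycle, then $G$ is full.
\end{claims}
\end{theoremext}

\begin{proof}[Proof of Lemma~\ref{lem:perm}]
(a) If $\supp K\neq\Omega$, then this is Theorem~\ref{thm:jordan}(a). If $\supp K=\Omega$ and $k=1$, then $K$ contains $\Alt\Omega$, which is $2$-transitive since $n\geq5$.

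(b) We refer to the $n$ sets of size $k$ as blocks. We first show that the union of any three blocks is the support of an element of~$K$.

By Bertrand's postulate, there is an odd prime $p$ with $k<p\leq2k+1$. Given $p$ blocks, choose an element of $K$ that permutes them cyclically and preserves each of the other blocks. Its $k!$-th power still permutes the $p$ blocks cyclically, and it fixes all other points. Since $n\geq4k+1\geq2p-1$, we can choose two such powers $f$ and $h$ whose supports meet in exactly one block. We apply \eqref{eqn:comm} both to the action on $\Omega$ and to the action on the blocks. It shows that the commutator of $f$ and~$h$ is supported on three blocks and permutes them cyclically. Its support is therefore the union of these three blocks. As $K$ is $3$-transitive on the blocks, every union of three blocks arises by conjugation.

Let $w\in K$ be an element whose support is a union of three blocks, so that $|\supp w|=3k$. Fix a block $\Delta$ and a point $\omega\in\Delta$. Choose $\gamma$ uniformly at random among the elements of $G$ such that $\omega\in\gamma(\supp w)$. The stabilizer of $\omega$ is transitive on $\Omega\setminus\{\omega\}$. Hence each point other than $\omega$ lies in $\gamma(\supp w)$ with probability $(3k-1)/(|\Omega|-1)$. Since $|\Omega|\geq nk\geq4k^2+k$, the expected number of points of $\Delta\setminus\{\omega\}$ in $\gamma(\supp w)$ is
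\[
\frac{(k-1)(3k-1)}{|\Omega|-1}<1.
\]
So $w$ has a conjugate $w'\in G$ with $\supp w'\cap\Delta=\{\omega\}$.

The support of $w'$ meets at most $3k$ blocks, and so it misses at least $n-3k\geq2$ blocks. Let $w''\in K$ be an element whose support is the union of $\Delta$ and two of the missed blocks. The supports of $w'$ and $w''$ meet exactly in~$\omega$. By \eqref{eqn:comm} their commutator is a $3$-cycle, and $G$ is full by Theorem~\ref{thm:jordan}(b).
\end{proof}

\end{document}
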